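# Trapped water waves over nearly flat seabeds: the sharp threshold for uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract**

Coupled-mode theories reduce the scattering of water waves by a three-dimensional seabed to an exact system of horizontal equations. This system is uniquely solvable precisely when the seabed traps no wave. We determine how small a topography must be for trapping to be impossible. At every frequency, a topography supported in a disc of radius $R$ traps no wave if its $C^3$ norm is less than $c/\log R$. The condition is sharp: for every $m$, there are smooth topographies in that disc, of $C^m$ norm at most $C/\log R$, which trap a wave exactly. Moreover, every smooth compactly supported topography becomes trapping after a perturbation of this size. Thus no mild-slope or small-amplitude hypothesis that ignores the horizontal extent can guarantee uniqueness. The uniqueness proof uses a similarity principle for a nonlocal one-way wave equation. The trapped modes are obtained by converting the propagating mode completely into the first evanescent mode.

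**Table of contents**

1. Introduction
2. Exact reduction to finitely many modes
3. Uniqueness below the logarithmic threshold
4. An approximate trapped mode
5. Solvability of the linearized modal system
6. Exact trapped modes
7. Discussion and conclusions

Appendices A–C

## 1. Introduction

Coupled-mode theories replace a boundary-value problem in an elongated waveguide by horizontal equations for the amplitudes of its vertical modes. Athanassoulis and Papoutsellis [1], justifying the method of [2], proved that two additional boundary modes make this replacement exact for smooth nonplanar boundaries. An exact reformulation, however, is uniquely solvable only if the original problem is. A principal application is the scattering of water waves by a three-dimensional seabed that is flat outside a bounded region [3]. There, unique solvability is equivalent to the absence of *trapped modes*, that is, nonzero time-harmonic solutions of finite energy.

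Uniqueness is a classical difficulty of linear water-wave theory. Since John [4], it has been established under various restrictions on the geometry or the frequency; see [5]. McIver [6] and McIver and McIver [7] showed that it can fail in the presence of suitably shaped bodies. Further examples are surveyed in [8]. In channels, where only finitely many waves can radiate, embedded eigenvalues can be created by tuning finitely many parameters [9]. In the open sea, radiation must be cancelled in every direction. The studies of submerged sills and seamounts by Longuet-Higgins [10], Renardy [11], and Chamberlain and Porter [12] found waves that leak very slowly, but still leak.

For gentle topography one expects no trapping at all. Indeed, the mild-slope equation has no trapped modes over any smooth compactly supported topography, by Rellich's lemma and unique continuation. For the full problem, a Neumann series gives uniqueness when the amplitude is bounded by a negative power of the horizontal extent. This leaves two questions.

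**Q1.** How small must a topography be, in terms of its extent, for uniqueness to hold? Does a bound independent of the extent suffice?

**Q2.** Is there any seabed for which uniqueness survives all small, smooth, compactly supported perturbations?

Fix the frequency and $m\ge3$. Let $\varepsilon_m(R)$ be the infimum of the $C^m$ norms of the smooth trapping topographies supported in a disc of radius $R$. The answer to Q1 is

$$
\frac{c}{\log R}\le \varepsilon_m(R)\le\frac{C}{\log R}\qquad (R\ge R_0). \tag{1.1}
$$

The lower bound is Theorem 1 (section 3), and the upper bound is Theorem 2 (section 6). Theorem 2 also answers Q2 in the negative: trapping seabeds are dense in every $C^m$ norm.

The closest mathematical precedent is the Landis problem on the decay of solutions of $\Delta u+Vu=0$ in the plane, with $V$ bounded. Meshkov [13] constructed rapidly decaying solutions for complex $V$. For real $V$, Logunov, Malinnikova, Nadirashvili and Nazarov [14] excluded decay faster than $\exp(-C|x|\sqrt{\log|x|})$, and Kukavica and Xu [15] recently showed that this rate is sharp. These results suggest the logarithm in (1.1), but they do not apply to our problem, and we do not use them. Elimination of the evanescent modes leaves a nonlocal equation, for which the nodal-domain arguments of [14] are unavailable. In the opposite direction, the seabed cannot be read off from a proposed solution in the way that $V=-\Delta u/u$ can.

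We borrow several techniques. The similarity principle was applied to the Landis problem in [16]. Switching between waves of equal size is an idea of [13]. Resonant Bragg ripples are familiar from [17], and exponentially vanishing boundary weights from [18].

Section 2 reduces the problem exactly to one or two horizontal equations, and section 3 proves uniqueness. Section 4 constructs an approximate trapped mode, section 5 solves the linearized equations, and section 6 completes the construction. Three standard auxiliary arguments are given in the appendices.

## 2. Exact reduction to finitely many modes

### (a) *The problem and the reference waveguide*

Take the depth at infinity as the unit of length. Fix $\mu_0>0$, the squared frequency divided by gravity. A *topography* is a compactly supported function $b\in C^3(\mathbb R^2)$ with $1+b>0$. The fluid occupies $D_b=\{(x,z):-1-b(x)<z<0\}$. With $\mathbf N=(-\nabla b,-1)$, the potential satisfies

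$$
\mathsf A(b)\Phi:=\Big(\Delta\Phi,\ [\partial_z\Phi-\mu_0\Phi]_{z=0},\ [\mathbf N\cdot\nabla\Phi]_{z=-1-b}\Big)=0. \tag{2.1}
$$

**Definition 1.** The topography $b$ *traps* if (2.1) has a nonzero solution in $H^1(D_b)$. Such a solution may be taken real.

Let $k_0>0$ solve $k_0\tanh k_0=\mu_0$, and let $0<k_1<k_2<\dots$ solve $k_n\tan k_n=-\mu_0$. Put

$$
Z_0=\cosh k_0(z+1),\quad \lambda_0=k_0^2;\qquad Z_n=\cos k_n(z+1),\quad \lambda_n=-k_n^2\quad(n\ge1),
$$

and $\gamma_n=\|Z_n\|_{L^2(-1,0)}^{-2}$. We also write $\kappa(\sigma)=\sqrt{k_0^2+\sigma^2}$.

Throughout, $s>2$ is not an integer, and $B_R$ is the disc $|x|<R$. Constants may depend on $\mu_0$ and on smoothness indices, but never on $R$ or $\varepsilon$. For a weight $w>0$, the space $C^s_w$ has the norm

$$
\|f\|_{s,w}=\sup_x w(x)^{-1}\|f\|_{C^s(B(x,1))}.
$$

Functions on $D_b$ are transferred to $D_0$ by $z=(1+b)\tilde z$, and are normed in the same way over vertical cylinders. Then $\mathsf A(b)$ maps $C^s_w$ into $\mathsf D_w=C_w^{s-2}\times C_w^{s-1}\times C_w^{s-1}$, and is locally Lipschitz in $b\in C^s$.

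### (b) *The modal equations*

Let $\psi=[\Phi]_{z=-1-b}$, and define

$$
S_n(b)=\int_{-1-b}^{-1}Z_n\,dz=b+O(b^3),\qquad \varphi_n=\int_{-1-b}^0\Phi Z_n\,dz-S_n(b)\psi. \tag{2.2}
$$

We apply Green's formula to $\Phi$ and $v(x)Z_n(z)$, with $v\in C_c^\infty$, as in the nonlocal formulation of [19]. On the bottom,

$$
\mathbf N\cdot\nabla(vZ_n)=-\nabla\cdot(S_n(b)\nabla v)+S_n(b)(\Delta+\lambda_n)v .
$$

Hence every $\Phi\in C^s_w$ satisfies

$$
(\Delta+\lambda_n)\varphi_n+\nabla\cdot(S_n(b)\nabla\psi)=\Lambda_n\mathsf A(b)\Phi, \tag{2.3}
$$

where $\Lambda_n(F,f^+,f^-)=\int_{-1-b}^0FZ_n\,dz-Z_n(0)f^+-Z_n(-1-b)f^-$.

**Proposition 1 [Exact reduction].** *Let $N\in\{1,2\}$ and $0\le\tau<k_N$, and let $\log w$ be $\tau$-Lipschitz. If $\|b\|_{C^s}$ is small enough, the map*

$$
\big(\Phi,(g_n)_{n<N}\big)\mapsto\Big(\mathsf A(b)\Phi-\big(\textstyle\sum_{n<N}g_nZ_n,0,0\big),\ (\varphi_n)_{n<N}\Big) \tag{2.4}
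$$

*is an isomorphism of $C^s_w\times(C_w^{s-2})^N$ onto $\mathsf D_w\times(C^s_w)^N$. Its inverse is bounded, and is Lipschitz in $b\in C^s$. The smallness condition and the bounds depend on $w$ only through $\tau$.*

*Proof:* See Appendix A.

Given $\varphi=(\varphi_n)_{n<N}$, let $(\Phi,g)$ be the preimage of $(0,\varphi)$, and denote the bottom trace of $\Phi$ by $T(b)\varphi$. Note that $T(0)\varphi=\sum_{n<N}\gamma_n\varphi_n$. The Gram matrix of the $Z_n$ on $(-1-b,0)$ is invertible. Therefore, by (2.3), $\Phi$ solves (2.1) if and only if

$$
F_n(b,\varphi):=(\Delta+\lambda_n)\varphi_n+\nabla\cdot\big(S_n(b)\nabla T(b)\varphi\big)=0,\qquad n<N. \tag{2.5}
$$

No mode has been neglected in (2.5).

## 3. Uniqueness below the logarithmic threshold

**Lemma 1.** *For each $\tau>0$ there is $c>0$ with the following property. Let $R\ge2$ and $\varepsilon\log R\le c$. If $u\in C^2$ is real, is supported in $\overline B_R$, and satisfies*

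$$
|(\Delta+k_0^2)u(x)|\le\varepsilon\int e^{-\tau|x-y|}|u(y)|\,dy\qquad(x\in\mathbb R^2), \tag{3.1}
$$

*then $u=0$.*

*Proof:* Suppose that $u\neq0$, and put $\sigma=\tau/2$.

*Step 1. A one-way equation.* Let $j(t)=k_0J_1(k_0t)/t$, and set

$$
Qu=\partial_1u+\int_0^\infty j(t)u(x-te_1)\,dt .
$$

The Laplace symbol of $Q$ in $x_1$ is $\sqrt{\lambda^2+k_0^2}$. Thus $Q^2=\partial_1^2+k_0^2$, and $Q^{-1}$ has the kernel $J_0(k_0t)$. The function $F=Qu-i\partial_2u$ satisfies $(Q+i\partial_2)F=(\Delta+k_0^2)u$. Because $u$ is real,

$$
u(x)=\int_0^\infty J_0(k_0t)\operatorname{Re}F(x-te_1)\,dt. \tag{3.2}
$$

Both $F$ and $\nabla F$ are bounded, and they vanish unless $x_1\ge-R$ and $|x_2|\le R$. Hence $H=e^{-\sigma x_1-i\kappa(\sigma)x_2}F$ and $\nabla H$ decay like $e^{-\sigma|x|}$.

Write $d_tH=H(\cdot-te_1)-H$, and define

$$
LH=(\partial_1+i\partial_2)H+\int_0^\infty j(t)e^{-\sigma t}d_tH\,dt .
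$$

Since $\int_0^\infty j(t)e^{-\sigma t}dt=\kappa(\sigma)-\sigma$, we have $LH=e^{-\sigma x_1-i\kappa(\sigma)x_2}(\Delta+k_0^2)u$. By (3.1) and (3.2),

$$
|LH|\le C\varepsilon\,\rho*|H|,\qquad \operatorname{supp}LH\subset\overline B_R, \tag{3.3}
$$

where $\rho$ is the probability density proportional to $e^{-\sigma|x|/2}$. Appendix B shows that $\nabla L^{-1}$ is bounded in $L^2$ and in the BMO seminorm.

*Step 2. An integrating factor.* Put $a=LH/H$ where $|H|\ge\frac14\rho*|H|$, and $a=0$ elsewhere. Then $|a|\le C\varepsilon$ and $\operatorname{supp}a\subset\overline B_R$. We solve $e^{-\omega}Le^\omega=a$, that is,

$$
L\omega+\int_0^\infty j(t)e^{-\sigma t}\,\mathcal E(d_t\omega)\,dt=a,\qquad \mathcal E(y)=e^y-1-y. \tag{3.4}
$$

Fix a small $\delta>0$, depending only on $\sigma$ and $k_0$. First replace $d_t\omega$ in the integrand by its nearest point in the complex disc of radius $\delta(1+t)$. On that disc, $\mathcal E$ has Lipschitz constant at most $e^{\delta(1+t)}-1$. Also, $\|d_t\omega\|\le t\|\nabla\omega\|$ in both $L^2$ and BMO.

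The modified integral is therefore $C\delta$-Lipschitz as a map from $\nabla\omega\in L^2$ to $L^2$. Its BMO seminorm is at most $C\delta\|\nabla\omega\|_{\rm BMO}$. Picard iteration from $\omega=0$ gives a solution with

$$
\|\nabla\omega\|_{L^2}\le C\varepsilon R,\qquad\|\nabla\omega\|_{\rm BMO}\le C\varepsilon .
$$

The means of $\nabla\omega$ over discs of radius $R$ are at most $C\varepsilon$. Its means over unit discs are consequently at most $C\varepsilon\log R$. The John–Nirenberg and Morrey inequalities now give

$$
|\omega(x)-\omega(y)|\le C\varepsilon\log R\,(1+|x-y|)\le\delta(1+|x-y|), \tag{3.5}
$$

provided $c$ is small. The modification is thus inactive, and (3.4) holds.

*Step 3. Conclusion.* By (3.5), $G=e^{-\omega}H$ belongs to $H^1(\mathbb R^2)$. By (3.4),

$$
LG=e^{-\omega}(LH-aH)-\int_0^\infty j(t)e^{-\sigma t}(e^{d_t\omega}-1)\,d_tG\,dt. \tag{3.6}
$$

The last term has $L^2$ norm at most $C\delta\|\nabla G\|_{L^2}$.

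To estimate the first term, put $\rho_\delta=\rho\,e^{\delta(1+|x|)}$, which has mass at most 2, and

$$
\mathcal DG(x)=\int\rho_\delta(x-y)|G(y)-G(x)|\,dy,\qquad \|\mathcal DG\|_{L^2}\le C\|\nabla G\|_{L^2}.
$$

By (3.5), $|e^{-\omega}|\,(\rho*|H|)\le2|G|+\mathcal DG$. The function $LH-aH$ vanishes except where $|H|<\frac14\rho*|H|$. At those points the term $2|G|$ can be absorbed, so that $|e^{-\omega}|\,(\rho*|H|)\le2\mathcal DG$.

Equations (3.3) and (3.6) now yield

$$
\|\nabla G\|_{L^2}\le C\|LG\|_{L^2}\le C(\varepsilon+\delta)\|\nabla G\|_{L^2}.
$$

Hence $G=0$, and $u=0$ by (3.2), a contradiction. ∎

**Theorem 1 [Uniqueness].** *For each $\mu_0>0$ there is $c>0$ such that, for every $R\ge2$, no topography with*

$$
\operatorname{supp}b\subset \overline B_R,\qquad\|b\|_{C^3}\le\frac{c}{\log R}
$$

*traps.*

**Proof**: Put $\varepsilon=\|b\|_{C^3}$, $s=5/2$ and $N=1$. Let $\Phi\in H^1(D_b)$ be a real solution of (2.1). By elliptic regularity, its $C^s$ norm is finite. Outside $B_R$, the amplitude $\varphi_0$ is a square-integrable solution of the Helmholtz equation. It vanishes there by Rellich's lemma.

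Fix $x$, and use Proposition 1 with $w=e^{\tau|\cdot-x|}$ and $\tau=k_1/2$. By (2.5),

$$
\|(\Delta+k_0^2)\varphi_0\|_{s-2,w}\le C\varepsilon\|\varphi_0\|_{s,w}.
$$

The interior Schauder estimate then gives

$$
\|\varphi_0\|_{s,w}\le C\varepsilon\|\varphi_0\|_{s,w}+C\int w^{-1}|\varphi_0|\,dy .
$$

We absorb the first term on the right and evaluate the preceding inequality at $x$. This gives (3.1) for $\varphi_0$, with $C\varepsilon$ in place of $\varepsilon$. Lemma 1 implies $\varphi_0=0$, and Proposition 1 implies $\Phi=0$. ∎

## 4. An approximate trapped mode

The propagating mode can decay in one direction, since $e^{-\sigma X}\cos(\kappa(\sigma)Y)$ solves the Helmholtz equation for every $\sigma$. Starting on a large circle with $\sigma=0$, we raise $\sigma$ to $k_1$ on both sides. At that rate the wave can be exchanged for the evanescent mode $e^{-k_1X}Z_1$.

Raising $\sigma$ requires new wave crests, which begin at phase vortices. Around each vortex we bring the local decay rate to $k_1$, so that the evanescent mode can fill the core. Doing this with error $\varepsilon$ takes a radius $e^{C/\varepsilon}$.

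In this section $\varepsilon$ is small, and $f=O(g)$ means that $|\partial^\alpha f|\le C_\alpha g$ for every multi-index $\alpha$. Fix a smooth function $\chi$, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$, with $\chi'>0$ on $(1,2)$ and $\chi(3/2)=1/2$.

### (a) *Construction in a half-plane*

Use Cartesian coordinates $x=(X,Y)$, with $X\ge0$. Put

$$
\zeta(\sigma)=(-\sigma,i\kappa(\sigma)),\qquad \kappa_*=\kappa(\sqrt\varepsilon).
$$

Choose a period $P\in[e^{3/\varepsilon},2e^{3/\varepsilon}]$ with $\kappa_*P\in4\pi\mathbb N$. The ambient decay rate is

$$
\sigma_0(X)=\sqrt\varepsilon\,\chi(\sqrt\varepsilon X)+(k_1-\sqrt\varepsilon)\,\chi(X/P^3).
$$

For each integer $j\ge1$ with $\kappa_*+2\pi j/P<\kappa(k_1)$, define $X_j\in(P^3,2P^3)$ by

$$
\kappa(\sigma_0(X_j))=\kappa_*+2\pi j/P .
$$

Consecutive $X_j$ are at least $cP^2$ apart. The *vortices* are the points $(X_j,lP)$, $l\in\mathbb Z$. Let $x_v$ be the vortex nearest to $x$, and let $\rho=|x-x_v|$.

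The function $n(X,Y)=1-\chi(X+\frac32)(1+e^{2\pi iY})$ equals 1 for $X\le-\frac12$, and equals $-e^{2\pi iY}$ for $X\ge\frac12$. Its zeros are the points $(0,l)$, $l\in\mathbb Z$, and they are nondegenerate. Set

$$
\sigma=k_1+(\sigma_0-k_1)\chi(\varepsilon\log\rho),\qquad \Sigma=\big(\zeta(\sigma)-\zeta(\sigma_0)\big)\cdot(x-x_v),
$$

$$
E=\exp\Big(-\int_0^X\sigma_0+i\kappa_*Y+\Sigma\Big)\prod_j\frac{n}{|n|}\Big(\frac{X-X_j}{P},\frac YP\Big). \tag{4.1}
$$

The functions $\sigma$, $\Sigma$ and $|E|$ are smooth. Moreover, $\Sigma=0$ for $\rho\ge e^{2/\varepsilon}$, and $\sigma=k_1$ for $\rho\le e^{1/\varepsilon}$.

Since $\rho\,|\nabla\sigma|\le C\varepsilon$ on the support of $\Sigma$, we have $\nabla\Sigma=\zeta(\sigma)-\zeta(\sigma_0)+O(\varepsilon)$. Each row of vortices adds $2\pi/P$ to the wavenumber in $Y$. Thus, for $X\ge2/\sqrt\varepsilon$ and $\rho\ge1$, the product in (4.1) has logarithmic gradient

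$$
i(\kappa(\sigma_0)-\kappa_*)e_2+O(\rho^{-1}+P^{-1}).
$$

It follows that, for $X\ge2/\sqrt\varepsilon$ and $\rho\ge\varepsilon^{-2}$,

$$
\nabla E/E=\zeta(\sigma)+O(\varepsilon),\qquad \nabla(\nabla E/E)=O(\varepsilon^2). \tag{4.2}
$$

Where $\rho\le2\varepsilon^{-2}$ or $X\ge2P^3$, the first relation improves to $\zeta(k_1)+O(\varepsilon^2)$. Its real part remains valid inside the cores $\rho<\varepsilon^{-2}$. For $X\le4/\sqrt\varepsilon$ we have exactly

$$
\nabla E/E=(-\sigma_0,i\kappa_*). \tag{4.3}
$$

Define $e^{i\Theta}=E/|E|$ and

$$
A=\chi(\varepsilon^2\rho)\Big(1-\chi\Big(\frac{X}{2P^3}\Big)\Big),\qquad A'=\sqrt\varepsilon\Big(1-\chi\Big(\frac{\sqrt\varepsilon X}2\Big)\Big),\qquad\Theta'=\frac{\kappa_*}{2}(\sqrt3X+Y).
$$

The primed quantities describe a weak oblique wave. It will remove a degeneracy in section 5, since a change of depth does not scatter a plane wave through a right angle at first order.

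Extend $E$, $A$ and $A'$ evenly to $X<0$, and keep the formula for $\Theta'$. The functions $E$, $A$, $A'$ and $e^{i\Theta'}$ are $P$-periodic in $Y$.

### (b) *Closing the strip into a ring*

Choose $R_1\in[P^4,2P^4]$ with $2\pi R_1\in P\mathbb N$. In polar coordinates put $X=r-R_1$ and $Y=R_1\theta$. On the annulus $\mathcal A=\{|X|\le5P^3\}$, this changes the preceding logarithmic gradients by $O(1/P)$.

For $|X|\ge4P^3$, the modulus $|E|$ is a constant multiple of $e^{-k_1|X|}$. By the asymptotics of the modified Bessel functions, we can multiply $|E|$ by a radial factor whose logarithmic gradient is $O(1/R_1)$ in $\mathcal A$, and obtain a smooth weight $w$ on $\mathbb R^2$ with

$$
w=c_-\mathrm I_0(k_1r)\quad(X\le-4P^3),\qquad w=c_+\mathrm K_0(k_1r)\quad(X\ge4P^3).
$$

Define

$$
\psi_0=w(A\cos\Theta+A'\cos\Theta'),\qquad\psi_1=w(1-A),\qquad\psi_*=\psi_0+\psi_1 .
$$

Write $p=\nabla\log w$. On the supports of $A$ and $A'$, respectively, write $\xi=\nabla\Theta$ and $\xi'=\nabla\Theta'$. The construction has the following properties.

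**(P1)** On $\mathbb R^2$, $p=O(1)$ and $|p|\le k_1+C\varepsilon$. Outside $\mathcal A$, $A=A'=0$ and $(\Delta-k_1^2)w=0$.

**(P2)** In $\mathcal A$, $|p|+A'\ge\sqrt\varepsilon/2$. Wherever they are defined in $\mathcal A$, the following quantities are $O(\varepsilon)$:

$$
\nabla p,\quad\nabla\xi,\quad\nabla\xi',\quad\nabla A,\quad\nabla A',\quad p\cdot\xi,\quad|\xi|^2-|p|^2-k_0^2 .
$$

**(P3)** On $\mathcal A\cap\operatorname{supp}(1-A)$ these quantities, and also $|p|^2-k_1^2$, are $O(\varepsilon^2)$.

**(P4)** On $\operatorname{supp}A'$ we have $A=1$, $p=O(\sqrt\varepsilon)$, $|\xi'|^2=k_0^2+O(\varepsilon)$ and $\xi\cdot\xi'=k_0^2/2+O(\varepsilon)$.

### (c) *The ripples*

**Lemma 2.** *There are smooth real functions $b_*,\varphi_{*0},\varphi_{*1}$ such that, for $n=0,1$,*

$$
b_*=O(\varepsilon),\qquad\varphi_{*n}-\psi_n/\gamma_n=O(\varepsilon w),\qquad(\Delta+\lambda_n)\varphi_{*n}+\nabla\cdot(b_*\nabla\psi_*)=O(\varepsilon^{3/2}w).
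$$

*All three left-hand sides are supported in $\mathcal A$.*

*Proof:* By (P1) and (P3), $(\Delta+\lambda_1)\psi_1$ is $O(\varepsilon^2w)$ and is supported in $\mathcal A$. Put $\eta=p+i\xi$ and $\eta'=p+i\xi'$. Then

$$
(\Delta+\lambda_0)\psi_0=w\operatorname{Re}(ae^{i\Theta}+a'e^{i\Theta'}),\qquad a=A(\eta\cdot\eta+k_0^2+\nabla\cdot\eta)+2\eta\cdot\nabla A+\Delta A,
$$

and $a'$ is given by the same formula with primes.

Both $a$ and $a'$ are $O(\varepsilon)$, and their gradients are $O(\varepsilon^{3/2})$. For $|X|\ge4/\sqrt\varepsilon$ this follows from (4.2). For $|X|\le4/\sqrt\varepsilon$ it follows from (4.3): up to $O(1/P)$, each is $\varepsilon$ times a function of $\sqrt\varepsilon X$ with bounded derivatives. On $\operatorname{supp}(1-A)$ we have $a=O(\varepsilon^2)$ and $a'=0$.

Take

$$
b_*=\operatorname{Re}\big(\hat b\,e^{2i\Theta}+\hat b'e^{i(\Theta+\Theta')}\big),\qquad\hat b=-\frac{2a}{\gamma_0\,\bar\eta\cdot\eta},\qquad\hat b'=-\frac{2a'}{\gamma_0\,\bar\eta\cdot\eta'}.
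$$

The denominators are bounded away from zero by (P2) and (P4). In $\nabla\cdot(b_*\nabla\psi_*)$ we may replace $\psi_*$ by $w\cos\Theta$, at a cost $O(\varepsilon^{3/2}w)$. To the same accuracy, the $\hat b'$ term contributes

$$
\tfrac12w\operatorname{Re}\Big(\hat b'\,\bar\eta\cdot\eta'\,e^{i\Theta'}+\hat b'\,\eta\cdot(\eta'+2i\xi)\,e^{i(\Theta'+2\Theta)}\Big).
$$

The $\hat b$ term contributes the same expression without primes. These contributions cancel the phases $\Theta$ and $\Theta'$ in the equation with $n=0$.

Every remaining term has the form $w\operatorname{Re}(\hat ce^{i\Xi})$, with $\hat c=O(\varepsilon)$ and $\nabla\hat c=O(\varepsilon^{3/2})$. For $n=0$ the phase $\Xi$ is $3\Theta$ or $\Theta'+2\Theta$. For $n=1$ it may also be $\Theta$ or $\Theta'$. In all these cases, (P2) and (P4) show that

$$
q=(p+i\nabla\Xi)\cdot(p+i\nabla\Xi)+\lambda_n
$$

satisfies $\operatorname{Re}q\le-k_0^2$. Adding $-w\operatorname{Re}(\hat ce^{i\Xi}/q)$ to $\psi_n/\gamma_n$ removes the term up to $O(\varepsilon^{3/2}w)$. This defines $\varphi_{*n}$. ∎

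## 5. Solvability of the linearized modal system

The corrections will be supported in the closure of $\mathbb D=B_{2R_1}$. On $\mathbb D$ put

$$
d=\min\{1,(2R_1-|x|)/4\},\qquad\ell=d^2,\qquad\varpi=e^{-1/d}.
$$

Each disc $B(x,2\ell(x))$ lies in $\mathbb D$, and on it each of $\ell,\varpi,w$ varies by a bounded factor.

Choose a Whitney cover by discs $\mathbb B_i=B(x_i,\ell_i)$, where $\ell_i=\ell(x_i)$. Its centres are $c\ell_i$-separated, and the doubled discs have bounded overlap. Let $\chi_i$ be a subordinate partition of unity with $|\partial^\alpha\chi_i|\le C_\alpha\ell_i^{-|\alpha|}$.

For a weight $W$, set

$$
[f]_{t,W}=\sup_{x\in\mathbb D}W(x)^{-1}\|f(x+\ell(x)\,\cdot)\|_{C^t(B_1)}.
$$

Define spaces of real triples $U=(\beta,u_0,u_1)$ and real pairs $f=(f_0,f_1)$ by the norms

$$
\|U\|_{\mathcal X_t}=[\beta]_{t,\varpi\ell}+[u_0]_{t,w\varpi\ell^2}+[u_1]_{t,w\varpi\ell^4},\qquad\|f\|_{\mathcal Y_t}=[f_0]_{t-2,w\varpi}+[f_1]_{t-2,w\varpi\ell^2}.
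$$

Extension by zero maps $\mathcal X_s$ boundedly into $C^s\times C^s_w\times C^s_w$. The operator

$$
\mathcal LU=\big((\Delta+\lambda_0)u_0+\nabla\cdot(\beta\nabla\psi_*),\ (\Delta+\lambda_1)u_1-u_0\big) \tag{5.1}
$$

is bounded from $\mathcal X_s$ to $\mathcal Y_s$, uniformly in $\varepsilon$.

**Lemma 3.** *For each $\delta>0$ there is $M$ such that the following holds for all small $\varepsilon$. If $\|f\|_{\mathcal Y_{s+2}}\le1$, then some $U$ satisfies*

$$
\|U\|_{\mathcal X_{s+1}}\le M\varepsilon^{-1/2},\qquad\|\mathcal LU-f\|_{\mathcal Y_s}\le\delta .
$$

*Proof:* It suffices to treat $f$ with compact support in $\mathbb D$. The general case follows by truncating $\sum\chi_if$ and applying the Arzelà–Ascoli theorem. Suppose that the assertion fails along a sequence with $\varepsilon\to0$ and $M\to\infty$. We pass to subsequences without comment.

*Step 1. Localization of an obstruction.* By the Hahn–Banach theorem, there is a functional $\Lambda$ of norm one on $\mathcal Y_s$ with

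$$
\Lambda f\ge\delta,\qquad\|\Lambda\circ\mathcal L\|_{\mathcal X_{s+1}^*}\le C\sqrt\varepsilon/M .
$$

Let $a_j$ and $e_j$ be the norms of $\Lambda$ and $\Lambda\circ\mathcal L$ on elements supported in $\mathbb B_j$. Put

$$
t_j=a_j+M\varepsilon^{-1/2}e_j,\qquad c_j=|\Lambda(\chi_jf)| .
$$

Bounded overlap gives $\sum t_j\le C$, while $\sum c_j\ge\delta$.

The numbers $\Gamma_{ij}=(\ell_i\ell_j)^3(\ell_i+\ell_j+|x_i-x_j|)^{-6}$ satisfy $\sum_i\Gamma_{ij}\le C$. Indeed, the discs with $\ell_i$ comparable to $2^l\ell_j$ contribute at most $C2^{-|l|}$. Hence there is an index $i$ with $c_i>0$ and

$$
\sum_j\Gamma_{ij}t_j\le C\delta^{-1}c_i. \tag{5.2}
$$

Introduce coordinates $x=x_i+\ell_iy$, with a rotation to be specified. A subscript $i$ on $w$ or $\varpi$ denotes the value at $x_i$. For a test function $g(y)$, define distributions by

$$
v_0(g)=c_i^{-1}\Lambda(w_i\varpi_ig,\,0),\qquad v_1(g)=c_i^{-1}\Lambda(0,\,w_i\varpi_i\ell_i^2g).
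$$

By (5.2), these are locally bounded in the dual of $C^{s-2}$. Testing $\Lambda\circ\mathcal L$ on each component of $U$ gives, in distributions,

$$
(\Delta+\ell_i^2\lambda_0)v_0-v_1=o(\sqrt\varepsilon),\qquad(\Delta+\ell_i^2\lambda_1)v_1=o(\sqrt\varepsilon),\qquad V\cdot\nabla v_0=o(\sqrt\varepsilon), \tag{5.3}
$$

where $V(y)=w_i^{-1}(\nabla\psi_*)(x_i+\ell_iy)$.

The rescaled domains converge to a plane or a half-plane, and $(v_0,v_1)$ converges weakly there. The limit is nonzero, because the rescaled functions $\chi_if$ are bounded in $C^s$, converge in $C^{s-2}$, and have pairings of modulus one with $(v_0,v_1)$. By the first equation of (5.3), the limit $v$ of $v_0$ is itself nonzero. With $\ell_\infty=\lim\ell_i$, it satisfies

$$
\mathcal Pv:=(\Delta+\ell_\infty^2\lambda_0)(\Delta+\ell_\infty^2\lambda_1)v=0,\qquad V_\infty\cdot\nabla v=0 .
$$

In particular, $v$ is real analytic. Let $W_\infty=\lim w\varpi/(w_i\varpi_i)$. By (5.2) and interior elliptic estimates, away from the boundary of the limit domain,

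$$
|v(y)|\le C(1+|y|)^6/W_\infty(y). \tag{5.4}
$$

*Step 2. The nondegenerate limits.* We show that $v=0$ in every case.

**(i)** Suppose that $x_i$ stays at bounded distance from $\partial\mathbb D$. Direct $y_1$ radially outwards. Since $\psi_*=c_+\mathrm K_0(k_1r)$ there, $\partial_1v=0$.

If $d(x_i)\to0$, the limit domain is the plane and $W_\infty=e^{-y_1/4}$. Otherwise it is a half-plane, and $W_\infty$ is comparable to $e^{-k_1\ell_\infty y_1}$ as $y_1\to-\infty$. In both cases (5.4) gives $v\to0$ as $y_1\to-\infty$. Thus $v=0$.

In the remaining cases $\ell_i=1$ and the limit domain is the plane. Constant solutions of $\mathcal Pv=0$ then vanish.

**(ii)** If $x_i$ is bounded, $V_\infty$ is a multiple of the gradient of $\mathrm I_0(k_1|x|)$. Thus $v$ is constant along rays from the origin. It is therefore constant, and hence zero.

**(iii)** Suppose that $|x_i|\to\infty$ and $|p(x_i)|\to\sigma>0$. By (P1)–(P4), after a rotation, $W_\infty=e^{-\sigma y_1}$ and

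$$
\psi_*/w_i\to e^{-\sigma y_1}g(y_2),\qquad g=\alpha\cos(\kappa(\sigma)y_2+\vartheta)+1-\alpha,\quad0\le\alpha\le1 .
$$

So $v$ is constant along the trajectories of $(-\sigma g,g')$. On a trajectory starting where $g>0$, the value of $g$ does not decrease, $y_2$ stays bounded, and $y_1\to-\infty$. By (5.4), $v$ vanishes on the nonempty open set $\{g>0\}$. By analyticity it vanishes everywhere.

*Step 3. The degenerate limit.* It remains to consider $|x_i|\to\infty$ and $p(x_i)\to0$. Then $x_i\in\mathcal A$, and $A=1$ near $x_i$. Put $\nu=|p(x_i)|+A'(x_i)$. By (P2), $\sqrt\varepsilon/2\le\nu\to0$.

Rotate so that $\xi(x_i)=(0,\kappa_i)$, where $\kappa_i\to k_0$. By (P2) and (P4), locally with all derivatives,

$$
\psi_*/w_i=\cos(\kappa_iy_2+\vartheta_i)+\nu\,(\psi^1+o(1)),\qquad\psi^1=\alpha_1y_1\cos(k_0y_2+\vartheta)+\alpha_2\cos(\xi'\cdot y+\vartheta').
$$

Here $|\alpha_1|+\alpha_2=1$, and $\xi'_1\ne0$ if $\alpha_2\neq0$.

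Set $\varsigma=\sin(\kappa_iy_2+\vartheta_i)$ and $q=\partial_2v_0/\nu$. Dividing (5.3) by $\nu$, we obtain

$$
\mathcal Pq\to0,\qquad\varsigma q\to k_0^{-1}\nabla\psi^1\cdot\nabla v. \tag{5.5}
$$

The fourfold commutator of $\mathcal P$ with $\varsigma$ is multiplication by $24\kappa_i^4(1-\varsigma^2)^2$. It is also a linear combination of the operators $\varsigma^{4-l}\mathcal P\varsigma^l$, $0\le l\le4$. Hence (5.5) shows that $(1-\varsigma^2)^2q$ converges. Since

$$
q=(1-\varsigma^2)^2q+(2\varsigma-\varsigma^3)\,\varsigma q,
$$

the distributions $q$ converge too. Their limit $q_\infty$ solves $\mathcal Pq_\infty=0$, and is therefore smooth.

It follows that $\partial_2v=\lim\nu q=0$, and that

$$
\partial_1\psi^1\,v'(y_1)=k_0\sin(k_0y_2+\vartheta)\,q_\infty .
$$

Restrict this identity to a line on which the sine vanishes. On that line,

$$
\partial_1\psi^1=\pm\alpha_1-\alpha_2\xi_1'\sin(\xi_1'y_1+\text{const}),
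$$

which has only isolated zeros. Thus $v$ is constant, and hence zero. In every case we have contradicted Step 1. ∎

**Proposition 2.** *For small $\varepsilon$ there is a map $\mathcal S:\mathcal Y_s\to\mathcal X_s$, not necessarily linear, such that*

$$
\|\mathcal Sf\|_{\mathcal X_s}\le C\varepsilon^{-1/2}\|f\|_{\mathcal Y_s},\qquad\|\mathcal L\mathcal Sf-f\|_{\mathcal Y_s}\le\tfrac13\|f\|_{\mathcal Y_s}.
$$

*The first component $\beta$ of $\mathcal Sf$ satisfies $[\beta]_{t,\varpi\ell}\le C(t,\varepsilon)\|f\|_{\mathcal Y_s}$ for every $t$.*

*Proof:* Let $\|f\|_{\mathcal Y_s}=1$. Let $\mathcal N$ be the kernel $(2\pi)^{-1}\log|x|$, cut off smoothly inside $B_1$, and put

$$
u_n=\sum_i\mathcal N(\cdot/\ell_i)*(\chi_if_n).
$$

By the Schauder estimates, $\|(0,u_0,u_1)\|_{\mathcal X_s}\le C$. The remainder $f-\mathcal L(0,u_0,u_1)$ gains two derivatives, and has norm at most $C$ in $\mathcal Y_{s+2}$. Apply Lemma 3 to this remainder, with $\delta$ so small that the error is at most $1/4$.

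The resulting $\beta$ satisfies $[\beta]_{s+1,\varpi\ell}\le C\varepsilon^{-1/2}$. Mollify each $\chi_i\beta$ at scale $\varepsilon\ell_i$. This gives the bounds for all $t$, and changes $[\beta]_{s,\varpi\ell}$ and the error by at most $C\sqrt\varepsilon$. ∎

## 6. Exact trapped modes

**Theorem 2 [Trapping by arbitrarily small perturbations].** *Let $\mu_0>0$ and $m\in\mathbb N$. Let $b_0\in C_c^\infty(\mathbb R^2)$ satisfy $1+b_0>0$; the flat bottom $b_0=0$ is allowed. There are $C$ and $R_0$ such that, for every $R\ge R_0$, there is a function*

$$
b\in C_c^\infty(B_R),\qquad\|b\|_{C^m}\le\frac{C}{\log R},
$$

*for which $b_0+b$ traps. The trapped mode decays exponentially.*

**Proof**: Fix $s>\max\{m,2\}$ and put $\varepsilon=13/\log R$. For large $R$ we have $2R_1<R$. By (P1), Proposition 1 applies with $N=2$, the weight $w$ of section 4, and $\tau=(k_1+k_2)/2$.

### (a) *The flat bottom*

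For $U=(\beta,u_0,u_1)\in\mathcal X_s$ with $\|U\|\le\varepsilon^{3/4}$, put

$$
b=b_*+\beta,\qquad\varphi_0=\varphi_{*0}+u_0,\qquad\varphi_1=\varphi_{*1}+u_0-(\lambda_1-\lambda_0)u_1,\qquad\psi=T(b)\varphi .
$$

Equations (2.5) hold outside $\overline{\mathbb D}$. Inside $\mathbb D$ they are equivalent to $\mathcal G(U)=0$, where

$$
\mathcal G(U)=\Big(F_0,\ \frac{F_0-F_1}{\lambda_1-\lambda_0}\Big)=f_*+\mathcal LU+\mathcal Q(U).
$$

Here $f_*$ is formed from the residuals of Lemma 2, so that $\|f_*\|_{\mathcal Y_s}\le C\varepsilon^{3/2}$. The nonlinear part is

$$
\mathcal Q(U)=\Big(\nabla\cdot\big(b\nabla(\psi-\psi_*)+(S_0(b)-b)\nabla\psi\big),\ \frac{\nabla\cdot\big((S_0(b)-S_1(b))\nabla\psi\big)}{\lambda_1-\lambda_0}\Big).
$$

By Proposition 1 and Lemma 2,

$$
[b]_{s,\varpi\ell}+\|\psi-\psi_*\|_{s,w}\le C(\varepsilon+\|U\|).
$$

Both $b$ and $\psi$ are uniformly Lipschitz functions of $U$ in these norms. We also have the product estimates

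$$
[\nabla\cdot(b\nabla\psi)]_{s-2,w\varpi}\le C[b]_{s,\varpi\ell}\|\psi\|_{s,w},\qquad[\nabla\cdot(b^3\nabla\psi)]_{s-2,w\varpi\ell^2}\le C[b]^3_{s,\varpi\ell}\|\psi\|_{s,w}.
$$

Since $S_n(b)-b$ is $b^3$ times an entire function of $b$, it follows that $\mathcal Q$ takes values in $\mathcal Y_s$, with

$$
\|\mathcal Q(0)\|\le C\varepsilon^2,\qquad\|\mathcal Q(U)-\mathcal Q(U')\|\le C\varepsilon^{3/4}\|U-U'\|. \tag{6.1}
$$

Start with $U^0=0$, and use the iteration of Graves [20]:

$$
U^{j+1}=U^j-\mathcal S\mathcal G(U^j).
$$

Proposition 2 and (6.1) give, inductively,

$$
\|\mathcal G(U^{j+1})\|\le\big(\tfrac13+C\varepsilon^{1/4}\big)\|\mathcal G(U^j)\|\le\tfrac12\|\mathcal G(U^j)\|,\qquad\|U^{j+1}\|\le C\varepsilon^{-1/2}\varepsilon^{3/2}=C\varepsilon .
$$

The iterates thus stay in the permitted ball and converge to a zero of $\mathcal G$.

The last assertion of Proposition 2 shows that $[\beta]_{t,\varpi\ell}<\infty$ for every $t$. Hence $b$ is smooth on $\mathbb R^2$ and supported in $\overline{\mathbb D}$, and $\|b\|_{C^s}\le C\varepsilon$. The corresponding potential solves (2.1). It belongs to $C^s_w$, so it decays exponentially. It is nonzero because $\varphi_1=w/\gamma_1$ outside $\mathbb D$.

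### (b) *An arbitrary bottom*

If $b_0$ traps, take $b=0$. Its trapped mode decays exponentially, because its propagating part vanishes at large distances by Rellich's lemma. Otherwise we place $b_0$ at the centre of the ring, where $w$ is exponentially small. Constants may now depend on $b_0$.

Let $\mathsf D^-$ be the data space of section 2 with weight $e^{-k_1|x|/8}$. By Appendix C, $\mathsf A(b_0)$ has a bounded real right inverse from $\mathsf D^-$ to $C^s$.

Put $r_\varepsilon=4k_1^{-1}\log(1/\varepsilon)$. Let $\chi_1$ be a cutoff equal to 1 on $B_{r_\varepsilon}$ and supported in $B_{r_\varepsilon+1}$. Let $\chi_2$ equal 1 on $B_{r_\varepsilon+2}$ and be supported in $B_{r_\varepsilon+3}$.

As an operator from $C^s$ to $\mathsf D^-$, the difference $\mathsf A(b_0+\chi_2b)-\mathsf A(b_0)$ has norm at most $C\varepsilon^{-1/2}\|b\|_{C^s}$. For $\|b\|_{C^s}\le C\varepsilon^{3/4}$, a Neumann series therefore gives a bounded right inverse $\mathsf G(b)$ of $\mathsf A(b_0+\chi_2b)$. Its Lipschitz constant in $b$ is at most $C\varepsilon^{-1/2}$.

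The operator $\mathsf E(b)=\mathsf A(b_0+b)-\mathsf A(b)$ acts only over $\operatorname{supp}b_0$. Define

$$
\tilde\Phi=\Phi-\chi_1\mathsf G(b)\mathsf E(b)\Phi,\qquad\mathsf K(b)=-[\mathsf A(b),\chi_1]\,\mathsf G(b)\mathsf E(b).
$$

Then

$$
\mathsf A(b_0+b)\tilde\Phi=(\mathsf A(b)+\mathsf K(b))\Phi. \tag{6.2}
$$

Between $\operatorname{supp}b_0$ and $\operatorname{supp}\nabla\chi_1$, the weight $w=c_-\mathrm I_0(k_1r)$ increases by a factor of at least $\varepsilon^{-3}$. Hence $\mathsf K(b):C^s_w\to\mathsf D_w$ has norm, and Lipschitz constant in $b$, at most $C\varepsilon^2$. Its values are supported over $B_{r_\varepsilon+1}$.

Proposition 1 consequently remains true with $\mathsf A+\mathsf K$ in place of $\mathsf A$, and $T(b)$ changes by at most $C\varepsilon^2$. By (2.3), the modal equations become

$$
F_n+\Lambda_n\mathsf K(b)\Phi=0,\qquad n=0,1 .
$$

The new terms are supported far from $\partial\mathbb D$. Their size and their Lipschitz constant in $U$ are at most $C\varepsilon^2$, so (6.1) still holds. The iteration of part (a) now produces a solution of $(\mathsf A(b)+\mathsf K(b))\Phi=0$.

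By (6.2), $\tilde\Phi$ solves (2.1) over $b_0+b$. It agrees with $\Phi$ outside $B_{r_\varepsilon+1}$, so it is nonzero and decays exponentially. ∎

**Corollary 1.** *For every $\mu_0>0$ and $m\ge3$, the two-sided estimate (1.1) holds. For every $m$, the trapping topographies are dense, in the $C^m$ norm, among the smooth compactly supported topographies.*

## 7. Discussion and conclusions

At any fixed frequency, the threshold for uniqueness near a flat seabed is the product of the size of the topography and the logarithm of its extent. Below the threshold, the scattering problem is uniquely solvable, by Theorem 1 and Appendix C. The same is then true of any exact coupled-mode reformulation. This covers topographies of size $\varepsilon$ that extend over $e^{c/\varepsilon}$ wavelengths.

At extent $e^{C/\varepsilon}$, uniqueness can fail. The linear evolution problem then has a time-periodic solution of finite energy, so local energy decay fails as well. The mild-slope equation misses this phenomenon, even though the slopes and curvatures of the examples are arbitrarily small. Outside the disc $\mathbb D$, the trapped wave consists entirely of the evanescent modes that this equation discards.

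The examples are very large and are not proposed as practical designs. Theorem 1 shows that their size cannot be reduced, apart from the constant in the exponent. We have not determined that constant, nor the least smoothness needed in Theorem 1. Waveguides with several propagating modes, such as the acoustic ones discussed in [1], are not covered by our results.

## Appendix A. Proof of Proposition 1

The map (2.4) is Lipschitz in $b\in C^s$, uniformly in $w$. By a Neumann series, it suffices to treat $b=0$.

We first subtract a local extension of the boundary data. We then subtract a combination of the $Z_n$, $n<N$, with coefficients in $C^s_w$, which accounts for the prescribed amplitudes. It remains to solve $\Delta\Phi=F+\sum g_nZ_n$, with homogeneous boundary conditions and with $\Phi(x,\cdot)$ orthogonal to $Z_n$ for $n<N$. Projection determines $g_n=-\gamma_n\int FZ_n\,dz$. We may thus assume that $F$ has the same orthogonality and that $g=0$.

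On this subspace, the form $\int|\nabla\Phi|^2-\mu_0\int_{z=0}\Phi^2$ is at least $k_N^2\|\Phi\|^2_{L^2}$, and it is coercive in $H^1$. For compactly supported $F$, the Lax–Milgram lemma gives a solution.

Put $W=e^{-\tau'|x-y|}/w(x)$, where $\tau'=(k_N-\tau)/2$. Testing the equation with $W^2\Phi$, after first truncating $W$ from above, gives

$$
\big(k_N^2-(\tau+\tau')^2\big)\|W\Phi\|_{L^2}\le\|WF\|_{L^2}\le C\|F\|_{s-2,w}.
$$

Thus the $L^2$ norm of $\Phi$ over $B(y,2)$ is at most $Cw(y)\|F\|_{s-2,w}$. The Schauder estimates for oblique derivative problems [21, Chapter 6] give $\|\Phi\|_{s,w}\le C\|F\|_{s-2,w}$.

General $F$ is treated by exhaustion. The same weighted inequality proves uniqueness in $C^s_w$. ∎

## Appendix B. The operator $\nabla L^{-1}$

The symbol of $L$ is

$$
\hat L(\xi)=\sqrt{(\sigma+i\xi_1)^2+k_0^2}-\kappa(\sigma)-\xi_2=i\xi_1-\xi_2+\hat\mu(\xi_1),
$$

where $\hat\mu$ is the Fourier transform of a finite measure. The imaginary part vanishes only when $\xi_1=0$, so the only zero is $\xi=0$. The linear part there is $i\sigma\xi_1/\kappa(\sigma)-\xi_2$. Hence $|\hat L|$ is comparable to $|\xi|$, which gives the $L^2$ bound.

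We use the following classical fact [22]. A multiplier satisfying the Mikhlin conditions $|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$ acts on $L^2\cap\mathrm{BMO}$ boundedly in the BMO seminorm. Convolution with a finite measure has the same property.

After multiplication by a smooth compactly supported cutoff, $\xi/\hat L$ is a Mikhlin multiplier. For the high frequencies, let $\chi$ be as in section 4. The function $h=\chi(|\xi|/M)/(i\xi_1-\xi_2)$ is the Fourier transform of an integrable function of norm at most $C/M$. For $|\xi|\ge2M$,

$$
\xi/\hat L=\xi h\,(1+\hat\mu h)^{-1}.
$$

The first factor is a Mikhlin multiplier. For large $M$, the second is the transform of a finite measure, by a Neumann series. ∎

## Appendix C. The Fredholm alternative

We recall the classical argument (compare [5]) in the spaces used above. Let $b_0\in C^s$ be a topography that does not trap.

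For $\mathsf f\in\mathsf D^-$, let $\varphi_0$ be the outgoing solution of $(\Delta+k_0^2)\varphi_0=\Lambda_0\mathsf f$, with $\Lambda_0$ taken at $b=0$. It is bounded in $C^s$. Invert (2.4) at $(\mathsf f,\varphi_0)$, with $b=0$, $N=1$ and $w=1$. By (2.3), $g_0=0$. This defines a bounded right inverse $\mathsf G_0:\mathsf D^-\to C^s$ of $\mathsf A(0)$.

For $0\le t\le1$, consider on $\mathsf D^-$ the operators

$$
\mathsf M_t=\mathsf A(tb_0)\mathsf G_0=I+(\mathsf A(tb_0)-\mathsf A(0))\mathsf G_0 .
$$

The Schauder estimates bound $\|\mathsf f\|$ by a constant times the sum of $\|\mathsf M_t\mathsf f\|$ and the maximum of $|\mathsf G_0\mathsf f|$ on a fixed compact set. Each $\mathsf M_t$ is therefore semi-Fredholm. By continuity in $t$, its index is zero.

If $\mathsf M_1\mathsf f=0$, then $\mathsf f$ has compact support, and $\Phi=\mathsf G_0\mathsf f$ solves (2.1) over $b_0$. At infinity, $\Phi$ is the outgoing wave $\gamma_0\varphi_0Z_0$ plus an exponentially decaying term. Green's formula shows that the outgoing flux is zero. By Rellich's lemma, $\varphi_0$ then vanishes at large distances. Thus $\Phi\in H^1$, and so $\Phi=0$ and $\mathsf f=0$.

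Hence $\mathsf M_1$ is invertible, and the outgoing problem is uniquely solvable. The operator $\operatorname{Re}(\mathsf G_0\mathsf M_1^{-1})$ is the required real right inverse. ∎
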